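# Transcendence and linear independence of canonical heights

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that on every elliptic curve over $\mathbb Q$ of rank $r\ge2$, almost every rational point has transcendental canonical height. At least $\lfloor r^2/4\rfloor$ of these heights are linearly independent over $\overline{\mathbb Q}$, even modulo $1$ and logarithms of algebraic numbers. We also prove that the cyclotomic $p$-adic height pairing has rank at least $r/2-1$. In particular it is nonzero for every $p$ when $r\geq 3$. Both results extend to abelian varieties.

## 1. Introduction

Tate's letter to Serre [Ta] gives a rapidly convergent series for the real local height on an elliptic curve $E/\mathbb Q$. The canonical height $\hat h(P)$ is a nonzero rational multiple of the sum of this series, plus a rational combination of logarithms of primes. This paper studies the arithmetic nature of these numbers.

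### Previous results

Silverman conjectured that a canonical height over $\overline{\mathbb Q}$ is either zero or transcendental. The conjecture originated with elliptic curves; see [Ng, Conjecture 1.1]. Nguyen [Ng] proved the transcendence of $\exp\hat h$, and some irrationality results for $\hat h$, in polynomial dynamics. His results do not cover elliptic curves. Bertrand [Be2, Be3] has studied the Néron–Tate pairing, and transcendence problems about it, through semi-abelian varieties. To my knowledge, no Néron–Tate height over a number field had been shown to be irrational, even non-constructively.

Schneider [Sc] conjectured that the cyclotomic $p$-adic height pairing is nondegenerate. It is known to be nonzero for CM elliptic curves (Bertrand [Be1]), for elliptic curves over $\mathbb Q$ at supersingular primes, and generically in certain CM families; see [BD]. For elliptic curves over $\mathbb Q$ with good ordinary reduction, nonvanishing is recorded as open in general in [DF].

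### New results

Let $\mathbb L\subset\mathbb C$ be the $\overline{\mathbb Q}$-vector space spanned by $1$ and all logarithms of nonzero algebraic numbers. If $h\notin\mathbb L$, then both $h$ and $e^h$ are transcendental. Write $\langle\ ,\ \rangle$ for the Néron–Tate pairing.

**Theorem 1.** *Let $E/\mathbb Q$ be an elliptic curve. Let $P_1,\dots,P_r$ and $Q_1,\dots,Q_s$ be two families in $E(\mathbb Q)$, each linearly independent. Then the numbers $\langle P_i,Q_j\rangle$ span a $\overline{\mathbb Q}$-subspace of $\mathbb C/\mathbb L$ of dimension at least $s(r-s)$.*

The two families may overlap.

**Corollary 2.** *Let $E/\mathbb Q$ be an elliptic curve of rank $r$.*

1. *If $P,Q\in E(\mathbb Q)$ are independent, then $\hat h(aP+bQ)\notin\mathbb L$ for all $(a,b)\in\mathbb Z^2$ outside at most two lines through the origin.*
2. *There are $\lfloor r^2/4\rfloor$ rational points whose heights are $\overline{\mathbb Q}$-linearly independent modulo $\mathbb L$. In particular, if $r\ge3$, some ratio of two heights is transcendental.*
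3. *No non-torsion rational point is orthogonal to two independent rational points.*
4. *For any $r$, some point of $E(\overline{\mathbb Q})$ has transcendental canonical height.*

For example, on $y^2+y=x^3+x^2-2x$, at least one of $(0,0)$, $(1,0)$, $(-2,0)$ has transcendental height. The bound in (2) is asymptotically half of the largest possible value, $r(r+1)/2$.

Now let $A/\mathbb Q$ be an abelian variety and $\nu>0$. Call a subgroup $X\subset A(\mathbb Q)$ **$\nu$-dense** if its image in $A/B$ has rank at least $\nu\dim(A/B)$ for every abelian subvariety $B$ defined over $\mathbb Q$. Theorem 1 follows from the next result.

**Theorem 3.** *If $X\subset A(\mathbb Q)$ is $\nu$-dense, then*
$$X^\perp=\{y\in A^\vee(\mathbb Q)\otimes\overline{\mathbb Q}:\ \langle x,y\rangle\in\mathbb L\text{ for all }x\in X\}$$
*has dimension at most $(\dim A)/\nu$ over $\overline{\mathbb Q}$.*

**Corollary 4.** *Let $A$ be an abelian variety over a number field $K$, and let $L$ be a symmetric ample line bundle on $A$. Suppose that $\operatorname{rank}A(K)>[K:\mathbb Q]\dim A$. Then the points $P\in A(K)$ with $\hat h_L(P)\in\mathbb L$ are zeros of a nonzero quadratic form on $A(K)\otimes\mathbb Q$. In particular, they have density zero when points are ordered by height.*

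**Theorem 5.** *Let $A/\mathbb Q$ be a $\mathbb Q$-simple abelian variety of dimension $g$ and rank $r$, and let $p$ be a prime. For every splitting of the Hodge filtration over $\mathbb Q_p$, the cyclotomic $p$-adic height pairing on $A(\mathbb Q)\times A^\vee(\mathbb Q)$ has rank at least $r/2-g$.*

Thus the canonical $p$-adic height of an elliptic curve over $\mathbb Q$ of rank at least $3$ is nonzero at every good ordinary prime.

These results do not settle either conjecture in full. They do not show that the height of a prescribed point is transcendental. Rank one is exactly the borderline of the archimedean argument, just as the four exponentials problem is the borderline of the six exponentials theorem.

### Method

Following Bloch [Bl], we read the height pairing from integral points of an extension $G$ of $A$ by a torus. We construct an auxiliary function in the style of Waldschmidt [W1, W2] and apply Philippon's zero estimate [Ph]. Algebraic coefficients are handled by restriction of scalars, as in Roy's strong six exponentials theorem [Ro]. Waldschmidt's general theorems on algebraic groups can probably be made to give weaker forms of some of our statements.

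The bounds here come from two features. First, the auxiliary function is periodic along the maximal compact subgroup of $G(\mathbb R)^0$, and has few significant Fourier coefficients. Second, its degree along the torus is $N$ times its degree along $A$, with $N\to\infty$, at no extra arithmetic cost. We obtain the matching zero estimate by pulling back under multiplication by $N$.

Throughout, $c$ denotes a positive constant that may change from line to line. It depends only on the fixed data, and never on the parameters $N,\lambda,D,S,\Sigma$ below. We use the sup norm for vectors and the $\ell^1$ norm for multi-indices.

## 2. Heights and extensions

### 2.1. Integral models

Let $A/\mathbb Q$ have dimension $g\geq1$. Fix a very ample line bundle $L$ that is the square of a symmetric line bundle. Let $\mathcal A/\mathbb Z$ be the identity component of the Néron model. Then $\mathcal A(\mathbb Z)$ has finite index in $A(\mathbb Q)$.

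The schemes $\mathcal A^n$ are regular, and their closed fibres are irreducible principal divisors. So line bundles on $A^n$ rigidified at the origin, and isomorphisms between them, extend uniquely to $\mathcal A^n$. Give each rigidified bundle the hermitian metric with translation-invariant curvature for which the rigidification has norm $1$. Isomorphisms of rigidified bundles are then isometries.

Rigidify $L$. For $x\in\mathcal A(\mathbb Z)$, let $\mathbf e_x$ generate the $\mathbb Z$-module $x^*L$. We have the standard formula
$$-\log\|\mathbf e_x\|=\hat h_L(x).\tag{1}$$
Indeed, the left side vanishes at $0$ and has degree at most $2$ in $x$, by the theorem of the cube. It also differs from a Weil height by a bounded function. To see this, note that the two local metrics agree at almost all primes, and are comparable at the other places by compactness of $\mathcal A(\mathbb Z_p)$ and $A(\mathbb R)$. These properties characterize $\hat h_L$.

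### 2.2. The extension

Let $\phi_L:A\to A^\vee$ be the polarization. Let $Y\subset\phi_L(\mathcal A(\mathbb Z))$ be a free subgroup with basis $\eta_j=\phi_L(y_j)$, where $y_j\in\mathcal A(\mathbb Z)$ and $1\le j\le s$. Let $M_j$ be the rigidified bundle on $\mathcal A$ of class $\eta_j$.

For $a\in\mathbb Z^s$, put $M^a=\bigotimes M_j^{a_j}$ and $y(a)=\sum a_jy_j$. Write $\mathrm{tr}_y$ for translation by $y$. By (1), there is an isomorphism on $\mathcal A$
$$\mathrm{tr}_{y(a)}^*L\simeq L\otimes M^a\quad\text{that multiplies norms by }e^{\hat h_L(y(a))}.\tag{2}$$

The scheme
$$\pi:\mathcal G=\operatorname{Spec}_{\mathcal A}\bigoplus_{a\in\mathbb Z^s}M^a\longrightarrow\mathcal A$$
is a smooth commutative group scheme. It is an extension of $\mathcal A$ by the split torus $T$ with character group $Y$. Let $G$ be its generic fibre, written additively. Put $\mathfrak g=\operatorname{Lie}G(\mathbb C)$ and
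$$\mathfrak t=\operatorname{Lie}T(\mathbb C)=\operatorname{Hom}(Y,\mathbb C)=\mathbb C^s.$$

A point $q\in G(\mathbb C)$ above $x$ is a tuple of nonzero linear forms $q_j$ on the fibres $M_{j,x}$. Define
$$\ell(q)=(\log\|q_j\|)_j\in\mathbb R^s.$$
Then $\ell$ is a continuous homomorphism with compact kernel, and $\ell(\exp w)=\operatorname{Re}w$ for $w\in\mathfrak t$.

Every $x\in\mathcal A(\mathbb Z)$ lifts to some $q\in\mathcal G(\mathbb Z)$, because $\operatorname{Pic}\mathbb Z=0$. For such a lift, (1) and (2) give
$$\ell(q)_j=\hat h_L(x+y_j)-\hat h_L(x)-\hat h_L(y_j)=\langle x,\eta_j\rangle.\tag{3}$$

### 2.3. Test sections

A section of $L^n\otimes M^a$ defines a section $\varphi$ of $\pi^*L^n$ of *weight* $a$, meaning that $\varphi(q+\exp w)=e^{a\cdot w}\varphi(q)$ for $w\in\mathfrak t$. The norm $\|\varphi(q)\|$ is $e^{a\cdot\ell(q)}$ times the norm of the original section at $\pi(q)$.

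**Lemma 6.** *Let $\lambda,N\geq1$ be integers and put $U=\lambda N^2$. There is a $\mathbb C$-linearly independent family $\mathcal F(\lambda,N)$ of $(\lambda N+1)^s\binom{\lambda+g}{g}$ sections of $\pi^*L^{2\lambda}$ on $\mathcal G$. Each member $\varphi$ has a weight in $[0,\lambda N]^s$ and satisfies*
$$\log\|\varphi(q)\|\le c\bigl(U+\lambda N|\ell(q)|\bigr)\qquad(q\in G(\mathbb C)).\tag{4}$$

*Proof.* Fix $\theta_0,\dots,\theta_g\in H^0(\mathcal A,L)$ with $\theta_1/\theta_0,\dots,\theta_g/\theta_0$ algebraically independent. Write each integer vector $a\in[0,\lambda N]^s$, in one chosen way, as $a^{(1)}+\dots+a^{(\lambda)}$ with integer vectors $a^{(i)}\in[0,N]^s$. By (2),
$$\prod_{i=1}^{\lambda}\mathrm{tr}_{y(a^{(i)})}^*\theta_0$$
is a nonzero integral section of $L^\lambda\otimes M^a$ of sup norm at most $e^{c\lambda N^2}$. Multiply it by each monomial of degree $\lambda$ in $\theta_0,\dots,\theta_g$. The resulting sections satisfy (4). They are independent because distinct weights are independent and so are the monomials. ∎

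### 2.4. A periodic frame

**Lemma 7.** *The pullback of $L$ to $\operatorname{Lie}A(\mathbb C)$ has a nowhere vanishing holomorphic section $\psi$ that is invariant under the real periods. It satisfies $\|\psi(z)\|=1$ for real $z$, and $\|\psi(z)\|\ge e^{-c|\operatorname{Im}z|^2}$ for all $z$.*

*Proof.* Use the Appell–Humbert description of $L$, with hermitian form $R$. The semicharacter is trivial because $L$ is the square of a symmetric bundle. Since $L$ is defined over $\mathbb R$, the form $R$ is real on $\operatorname{Lie}A(\mathbb R)$. Let $R_0$ be the $\mathbb C$-bilinear extension of this real form.

The function $\exp(\frac\pi2R_0(z,z))$ transforms under a real period $\omega$ by the factor of automorphy $\exp(\pi R(z,\omega)+\frac\pi2R(\omega,\omega))$. The norm of the corresponding section is
$$\exp\bigl(\tfrac\pi2(\operatorname{Re}R_0(z,z)-R(z,z))\bigr)=\exp\bigl(-\pi R(\operatorname{Im}z,\operatorname{Im}z)\bigr).\qquad∎$$

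## 3. A zero estimate

Work over $\mathbb C$. Let $\mathbf G=\mathbb G_a^n\times G$ and $d=\dim\mathbf G$, with coordinates $t$ on $\mathbb G_a^n$. Let $W\subset\operatorname{Lie}\mathbf G$ be a subspace. Let $\Sigma\subset\mathbf G(\mathbb C)$ be a finite set containing $0$, and let $\Sigma(d)$ be the set of sums of $d$ elements of $\Sigma$.

A vector group and a semi-abelian variety have no nontrivial common quotient. Hence every connected algebraic subgroup of $\mathbf G$ is a product $H=H_0\times H_1$. For such $H$, put
$$n'=n-\dim H_0,\qquad d_W=\dim W/(W\cap\operatorname{Lie}H),$$
and let $s'$ and $g'$ be the dimensions of the toric and abelian parts of $G/H_1$.

We use the following form of [Ph, Théorème 2.1].

**Philippon's zero estimate.** *Fix a projective embedding of $G$, and let $D,U\ge1$ and $S\ge0$ be integers. Let $P$ be a polynomial of degree at most $D$ in $t$ and homogeneous of degree $U$ in the projective coordinates, not identically zero on $\mathbf G$. Suppose that all its derivatives along $W$ of order at most $dS$ vanish on $\Sigma(d)$. Then there is a connected algebraic subgroup $H\ne\mathbf G$ with*
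$$(S+1)^{d_W}\cdot\#\bigl((\Sigma+H)/H\bigr)\le cD^{n'}U^{s'+g'}.$$

For our test sections, this improves by a power of $N$.

**Lemma 8.** *Let $f\neq0$ be a linear combination of the sections $t^\alpha\varphi$, with $|\alpha|\le D$ and $\varphi\in\mathcal F(\lambda,N)$. Suppose that all its derivatives along $W$ of order at most $dS$ vanish on $\Sigma(d)$. Then there is a connected algebraic subgroup $H\ne\mathbf G$ with*
$$(S+1)^{d_W}\cdot\#\bigl((\Sigma+H)/H\bigr)\cdot N^{s'+2g'}\le cD^{n'}U^{s'+g'},\qquad U=\lambda N^2.\tag{5}$$

*Proof.* Let $\overline G$ be the $(\mathbb P^1)^s$-bundle over $A$ compactifying $G$. Let $Z$ be its boundary divisor, and put $\mathcal N=\pi^*L^2(Z)$. Fix a projectively normal embedding of $\overline G$ for which $\mathcal O(1)\otimes\mathcal N^{-1}$ has a nonzero section $\zeta$.

We have $[N]^*L\simeq L^{N^2}$, and pullback by $[N]$ multiplies weights by $N$. So $[N]^*f$ is a polynomial of degree at most $D$ in $t$, whose coefficients are sums of sections of $\pi^*L^{2U}$ with weights in $[0,U]^s$. These coefficients extend to sections of $\mathcal N^U$. Therefore $\zeta^U[N]^*f$ is represented by a polynomial as in Philippon's estimate. It satisfies the vanishing hypothesis for the set $\Sigma'=[N]^{-1}\Sigma$.

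Let $H$ be the resulting subgroup. As $H$ is divisible, the image of $\Sigma'$ in $\mathbf G/H$ is the full inverse image under $[N]$ of the image of $\Sigma$. Multiplication by $N$ on $\mathbf G/H$ is surjective, with kernel of order $N^{s'+2g'}$. This gives (5). ∎

## 4. The main proposition

Let $k\subset\mathbb C$ be a number field of degree $m\ge2$, with ring of integers $O$. Let $\sigma:k\to\mathbb C$ be the inclusion. Let $\mathbb L_k$ be the sum of $\overline{\mathbb Q}$ and the $k$-span of the logarithms of algebraic numbers.

Every $k\otimes\mathbb C$-module decomposes as $\mathfrak v=\bigoplus_\tau\mathfrak v_\tau$, over the embeddings $\tau:k\to\mathbb C$. We write $v_\sigma$ for the $\sigma$-component of a vector $v$. If $\mathfrak v$ is obtained from a $k$-vector space by applying $\otimes_{\mathbb Q}\mathbb C$, then $\dim\mathfrak v_\sigma=(\dim\mathfrak v)/m$. This applies to the complex Lie algebra of an abelian variety with an $O$-action defined over $\mathbb Q$.

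**Proposition 9.** *Let $O$ act over $\mathbb Q$ on an abelian variety $A/\mathbb Q$ of dimension $g$, and on $A^\vee$ by duality. Let $X\subset A(\mathbb Q)$ and $Y\subset A^\vee(\mathbb Q)$ be $O$-submodules. Put $s=\operatorname{rank}_{\mathbb Z}Y$ and $\mu=s/g$. Assume that $s>0$ and:*

- *(i) $X$ is $\nu$-dense;*
- *(ii) $\operatorname{rank}(Y\cap B)\le\mu\dim B$ for every $O$-stable abelian subvariety $B\subset A^\vee$ defined over $\mathbb Q$;*
- *(iii) for every $x\in X$, the $\sigma$-component of $h(x)=\langle x,\cdot\rangle\in\operatorname{Hom}(Y,\mathbb C)$ takes its values in $\mathbb L_k$.*

*Then $\mu\nu\le1$.*

*Proof.* Suppose that $\nu>1/\mu$. After replacing $Y$ by a multiple, we may assume that it is free and contained in $\phi_L(\mathcal A(\mathbb Z))$. Form $\mathcal G$ and $G$ as in §2.2.

The group $G$ is the Cartier dual of the 1-motive $[Y\to A^\vee]$. Hence $O$ acts on $G$ over $\mathbb Q$, compatibly with its actions on $A$ and on $\mathfrak t=\operatorname{Hom}(Y,\mathbb C)$.

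### Step 1. An analytic subgroup with algebraic points

Put $C=G(\mathbb R)^0\cap\ker\ell$. Then $G(\mathbb R)^0=C\times\exp(\mathbb R^s)$. So $C$ is a compact torus of dimension $g$, and it is the unique maximal compact subgroup of $G(\mathbb R)^0$. In particular it is $O$-stable. With $\mathfrak c=\operatorname{Lie}(C)\otimes\mathbb C$, we obtain a $k$-stable decomposition
$$\mathfrak g=\mathfrak c\oplus\mathfrak t.$$
Choose coordinates $\mathfrak c=\mathbb C^g$ in which $C=\mathbb R^g/\mathbb Z^g$. We identify $\mathfrak c$ with $\operatorname{Lie}A(\mathbb C)$, so that $\psi$ is $\mathbb Z^g$-periodic.

Put $n=s/m$, and identify $\mathfrak t_\sigma$ with $\mathbb G_a^n(\mathbb C)$ by evaluation at a $k$-basis of $Y\otimes\mathbb Q$. Let $\mathbf G=\mathbb G_a^n\times G$ and $d=\dim\mathbf G$. Define
$$\Phi:\mathfrak c\oplus\mathfrak t\to\mathbf G(\mathbb C),\qquad\Phi(z,w)=(w_\sigma,\exp(z+w)),$$
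$$W=\{(v_\sigma,v):v\in\mathfrak g,\ v_\sigma\in\mathfrak t_\sigma\}\subset\operatorname{Lie}\mathbf G.$$
The space $W$ is defined over $\overline{\mathbb Q}$. It lies in the image of $d\Phi$: if $v=z+w$ and $v_\sigma\in\mathfrak t_\sigma$, then $z_\sigma=0$, so $v_\sigma=w_\sigma$.

Choose $x_1,\dots,x_r\in X\cap\mathcal A(\mathbb Z)$ generating a subgroup of finite index in $X$, and choose lifts $q_i\in\mathcal G(\mathbb Z)$. After taking multiples, we may assume that $q_i\in G(\mathbb R)^0$. By (3),
$$q_i=\exp(z_i+h(x_i))\quad\text{with }z_i\in\mathbb R^g.$$

The map $h(x_i)_\sigma:Y\to\mathbb L_k$ is $O$-linear. Expanding its values on a $k$-basis gives
$$h(x_i)_\sigma=\beta_i+\sum_l(\log\alpha_l)\,b_{il},$$
where the $\alpha_l$ are algebraic, and $\beta_i:Y\to\overline{\mathbb Q}$ and $b_{il}:Y\to k$ are $O$-linear. Put
$$\vartheta_i=\sum_l(\log\alpha_l)\operatorname{Tr}_{k/\mathbb Q}\circ\, b_{il}\in\mathfrak t.$$
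Then $\exp\vartheta_i\in T(\overline{\mathbb Q})$ and $(h(x_i)-\vartheta_i)_\sigma=\beta_i$. Hence
$$\gamma_i:=\Phi(z_i,h(x_i)-\vartheta_i)=(\beta_i,\ q_i-\exp\vartheta_i)\in\mathbf G(\overline{\mathbb Q}).$$

### Step 2. The auxiliary section

Put $\kappa=m(g+4s+3)/s$. Fix $\varepsilon>0$ so small that
$$\varepsilon_0:=(\kappa d+d+1)\varepsilon<\min(1,\nu-1/\mu).$$
Put $u=m(1+1/\mu)+\kappa\varepsilon$, so that $u>2$. For a large integer $N$, set
$$\lambda=\lfloor N^{u-2}\rfloor,\qquad U=\lambda N^2,\qquad S=\lfloor UN^{-\varepsilon}\rfloor,\qquad D=\lfloor UN^{-2\varepsilon}\rfloor,$$
$$\rho=N^{1+\varepsilon},\qquad V=\lambda\rho^2=UN^{2\varepsilon}.$$

**Claim.** There is a nonzero combination $f$ of the sections $t^\alpha\varphi$, where $|\alpha|\le D$ and $\varphi\in\mathcal F(\lambda,N)$, with integer coefficients of absolute value at most $e^U$, such that $F(z,w)=f(\Phi(z,w))/\psi(z)^{2\lambda}$ satisfies
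$$|F(z,w)|\le e^{-V}\qquad\text{for }|\operatorname{Im}z|\le\rho/2,\ |w|\le\rho/2.\tag{6}$$

To prove this, first let $F$ be the function attached to a single section $t^\alpha\varphi$. It is entire and $\mathbb Z^g$-periodic in $z$. The map $\ell\circ\exp$ is $\mathbb R$-linear and vanishes on $\mathbb R^g$. So (4) and Lemma 7 give $|F|\le e^{cV}$ for $|\operatorname{Im}z|,|w|\le\rho$. Expand
$$F=\sum_{b\in\mathbb Z^g,\ j\in\mathbb N^s}F_{b,j}\,e^{2\pi ib\cdot z}w^j,\qquad\text{and put}\quad F^*_{b,j}=F_{b,j}\,e^{\pi\rho|b|}(\rho/2)^{|j|}.$$
On the domain in (6) we have $|F|\le\sum|F^*_{b,j}|$. Cauchy's inequalities give
$$|F^*_{b,j}|\le e^{cV}e^{-\pi\rho|b|}2^{-|j|}.$$
For a suitable constant $c_1$, the terms with $|b|>c_1V/\rho$ or $|j|>c_1V$ therefore contribute at most $e^{-3V}$. The number $J$ of remaining indices satisfies $J\ll(V/\rho)^gV^s$.

The number $I$ of sections $t^\alpha\varphi$ satisfies $I\gg D^{s/m}(\lambda N)^s\lambda^g$. Thus $I/J$ is at least a constant times $N$ raised to the power
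$$\frac{us}m-s-g-\varepsilon\Bigl(\frac{2s}m+g+2s\Bigr)\ \ge\ 3\varepsilon.$$
It follows that $IU/(JV)\to\infty$.

There are at least $e^{UI}$ combinations with integer coefficients in $[0,e^U]$. Their vectors of $J$ remaining coefficients $F^*_{b,j}$ lie in a union of at most $e^{cVJ}$ boxes of diameter $e^{-2V}$. Two combinations therefore fall in the same box. Their difference $f$ is nonzero by Lemma 6, and on the domain in (6) it satisfies
$$|F|\le Je^{-2V}+Ie^Ue^{-3V}\le e^{-V},$$
since $I$ and $J$ grow polynomially in $N$. This proves the claim.

### Step 3. Vanishing

Let $\Sigma=\{\sum n_i\gamma_i:0\le n_i\le N\}$. We show that all derivatives of $f$ along $W$ of order at most $dS$ vanish on $\Sigma(d)$.

Fix a number field $K\subset\mathbb C$ over which $W$, the $\beta_i$ and the $\exp\vartheta_i$ are defined. Fix a basis of $W$ consisting of invariant derivations $\partial_1,\partial_2,\dots$ of $(\mathbb G_a^n\times\mathcal G)_{O_K}$.

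Let $\gamma=\sum n_i\gamma_i$ with $0\le n_i\le dN$. Let $x,q,z,\beta,\vartheta$ be the corresponding combinations of the $x_i,q_i,z_i,\beta_i,\vartheta_i$. Put
$$f_1(t,q')=f(t+\beta,\ q'-\exp\vartheta).$$
This replaces $t^\alpha\varphi$ by $(t+\beta)^\alpha e^{-a\cdot\vartheta}\varphi$, where $a$ is the weight of $\varphi$. The number $e^{-a\cdot\vartheta}$ is a product of at most $c\lambda N^2=cU$ factors from a fixed finite subset of $K$. Also $D\log N=o(U)$. So the coefficients of $f_1$ in the basis $t^\alpha\varphi$ lie in $K$, have a common denominator $\Delta\le e^{cU}$, and have all conjugates bounded by $e^{cU}$.

Suppose that some derivative of order at most $dS$ is nonzero at $\gamma$. Choose one, $\partial^j$, of minimal order. For a local frame $\chi$ of $L$ at $x$ with $\chi(x)=\mathbf e_x$, put
$$\xi=\partial^j(f/\chi^{2\lambda})(\gamma)=\partial^j(f_1/\chi^{2\lambda})(0,q)\ne0.$$
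By minimality, $\xi$ does not depend on the choice of $\chi$, whether algebraic or analytic.

*Integrality.* For each prime $p$, take for $\chi$ a frame on a neighbourhood of $x(\operatorname{Spec}\mathbb Z_{(p)})$ in $\mathcal A$. The section $\Delta f_1$, the derivations and the point $(0,q)$ are all integral. Hence $\Delta\xi\in O_K$.

*Conjugates.* The point $(0,q)$ and the sections $t^\alpha\varphi$ are defined over $\mathbb Q$. So a conjugate of $\xi$ is obtained by conjugating the derivations and the coefficients of $f_1$. The lower derivatives still vanish, so we may compute it with the analytic frame
$$\chi=(\mathbf e_x/\psi(z))\,\psi.$$
Here the scalar $\mathbf e_x/\psi(z)$ has absolute value $e^{-\hat h_L(x)}\ge e^{-cN^2}$. On the translate by $(0,q)$ of the exponential of the unit polydisc, we have $|\ell|\le cN$ and $\|\chi\|\ge e^{-cN^2}$. By (4), the function being differentiated is at most $e^{cU}$ there. Cauchy's inequality costs a further factor $(cS)^{dS}=e^{o(U)}$. So every conjugate of $\xi$ is at most $e^{cU}$ in absolute value.

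*The given embedding.* We have $\gamma=\Phi(z,w)$ with $z$ real and $|w|\le cN$. Since $W$ lies in the image of $d\Phi$, the number $\xi$ is $(\psi(z)/\mathbf e_x)^{2\lambda}$ times a derivative of $F$ at $(z,w)$, of order at most $dS$ and along fixed vectors. The unit polydisc about $(z,w)$ lies in the domain in (6). Hence $|\xi|\le e^{cU-V}$.

Together these bounds give
$$1\le|N_{K/\mathbb Q}(\Delta\xi)|\le e^{cU-V}.$$
This is false for large $N$, which proves the vanishing.

### Step 4. Excluding the obstructing subgroup

Lemma 8 now gives a subgroup $H=H_0\times H_1\ne\mathbf G$ satisfying (5). Let $r'$ be the rank of the image of $X$ in $A/\pi(H_1)$. Then $\#((\Sigma+H)/H)\ge N^{r'}$. Put
$$\delta=n'+s'+g'-d_W=\operatorname{codim}(W+\operatorname{Lie}H).$$
Comparing powers of $N$ in (5) gives, for large $N$,
$$r'+s'+2g'\le u\delta+(d+1)\varepsilon\le m(1+1/\mu)\delta+\varepsilon_0.\tag{7}$$

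Let $H_2=\sum_{o\in O}oH_1$, a connected $O$-stable subgroup of $G_{\mathbb C}$. Put $B=\pi(H_2)$ and $A''=A/B$. Define $r'',s'',g''$ for $H_2$ as $r',s',g'$ were defined for $H_1$. They are at most $r',s',g'$ respectively. Put
$$a_1=\dim(\operatorname{Lie}A'')_\sigma,\qquad a_2=\dim(\operatorname{Lie}A''^\vee)_\sigma.$$
The subgroup $H_2$ need not be defined over $\mathbb Q$, so $a_1$ and $a_2$ may differ. We need four facts.

**(a) $\delta\le a_1+s''/m$.** The map $(t,v)\mapsto v_\sigma-t$ identifies $\operatorname{Lie}\mathbf G/W$ with $\mathfrak g_\sigma$. The image of $\operatorname{Lie}H$ contains the projection of $\operatorname{Lie}H_1$ to $\mathfrak g_\sigma$. This projection equals $(\operatorname{Lie}H_2)_\sigma$, because $O$ acts on $\mathfrak g_\sigma$ by scalars. So $\delta\le\dim\operatorname{Lie}(G/H_2)_\sigma=a_1+s''/m$.

**(b) $2g''=m(a_1+a_2)$.** The group $H_1(A'',\mathbb Q)$ is a $k$-vector space. Take $\sigma$-components in the Hodge sequence
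$$0\to(\operatorname{Lie}A''^\vee)^*\to H_1(A'',\mathbb C)\to\operatorname{Lie}A''\to0.$$

**(c) $r''\ge\nu ma_1$.** Let $B_1\subset B$ be the identity component of the Zariski closure of $X\cap B$. It is $O$-stable and defined over $\mathbb Q$, and $X\cap B_1$ has finite index in $X\cap B$. By (i),
$$r''\ge\nu\dim(A/B_1)=\nu m\dim\operatorname{Lie}(A/B_1)_\sigma\ge\nu ma_1.$$

**(d) $s''\le\mu\min(ma_2,g'')$.** The character group of the toric part of $G/H_2$ is an $O$-submodule $Y''\subset Y$ of $\mathbb Z$-rank $s''$. The extensions of $A$ attached to these characters are pulled back from $A''$. Hence $Y''\subset A''^\vee\subset A^\vee$. Let $B_2\subset A''^\vee$ be the identity component of the Zariski closure of $Y''$. It is $O$-stable and defined over $\mathbb Q$, so $s''\le\mu\dim B_2$ by (ii). Finally, $\dim B_2\le g''$ and $\dim B_2=m\dim(\operatorname{Lie}B_2)_\sigma\le ma_2$.

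From (7) and (a) we get
$$r''+2g''\le(1+1/\mu)ma_1+s''/\mu+\varepsilon_0.\tag{8}$$
Inserting (b), (c) and (d) gives $ma_1(\nu-1/\mu)\le\varepsilon_0$. By the choice of $\varepsilon$, this forces $a_1=0$.

Now (8) and (d) give $2g''\le g''+\varepsilon_0$, so $g''=0$ and $s''=0$. By (a), $\delta=0$. Then (7) gives $s'=g'=0$, that is, $H_1=G$.

Since $H\ne\mathbf G$, we must have $n'\ge1$. The space $W$ projects onto $\mathfrak t_\sigma$, so $d_W=n'$. Inequality (5) becomes $(S+1)^{n'}\le cD^{n'}$. This is false for large $N$, because $S/D\to\infty$. The proposition is proved. ∎

## 5. The transcendence theorems

**Proof of Theorem 3.** Put $g=\dim A$. Let $y_1,\dots,y_n$ be a basis of $X^\perp$; we may assume $n\geq1$. Since $X$ is finitely generated, there is a number field $k\subset\mathbb C$ of degree $m\ge2$ such that $y_i\in A^\vee(\mathbb Q)\otimes k$ and $\langle X,y_i\rangle\subset\mathbb L_k$ for all $i$.

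Let $O^*$ be the inverse different of $k$, and put $\tilde A=A\otimes O^*\simeq A^m$. Its dual is $A^\vee\otimes O$, and its height pairing is
$$\langle x\otimes b,\ y\otimes a\rangle=\operatorname{Tr}(ab)\langle x,y\rangle=\sum_\tau\tau(ab)\langle x,y\rangle.\tag{9}$$

The group $X\otimes O^*\simeq X^m$ is $\nu$-dense in $\tilde A$. Indeed, filter a quotient of $A^m$ by the images of the first $i$ factors. Each graded piece is a quotient of $A$, in which the corresponding copy of $X$ has rank at least $\nu$ times the dimension. Summing over the pieces gives the assertion.

Let $Y_0\subset A^\vee(\mathbb Q)\otimes O$ be the inverse image of $\bigoplus_i ky_i$. It has rank $mn$. Among the nonzero $O$-stable abelian subvarieties $B\subset\tilde A^\vee$ defined over $\mathbb Q$, choose one maximizing
$$\mu=\operatorname{rank}(Y_0\cap B)/\dim B.$$
Then $\mu\ge n/g$.

Apply Proposition 9 to the quotient $B^\vee$ of $\tilde A$, the image of $X\otimes O^*$ in it, and $Y=Y_0\cap B$. Condition (i) passes to quotients, and (ii) holds by maximality. By (9) and functoriality of the pairing, the $\sigma$-component of $h(x\otimes b)$ is $y\mapsto b\langle x,y\rangle$, where the pairing is extended $k$-linearly. Its values on $Y$ lie in $\mathbb L_k$, so (iii) holds. We conclude that $n/g\le\mu\le1/\nu$. ∎

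**Proof of Theorem 1.** Take $A=E^s$, identified with its dual, and $X=\mathbb Z\cdot(Q_1,\dots,Q_s)$. Every nonzero quotient of $A$ over $\mathbb Q$ has a nonzero homomorphism to $E$ over $\mathbb Q$. Moreover $\operatorname{Hom}_{\mathbb Q}(E^s,E)=\mathbb Z^s$. As the $Q_j$ are independent, $X$ has infinite image in every such quotient. So $X$ is $(1/s)$-dense, and Theorem 3 gives $\dim X^\perp\le s^2$.

The kernel of the map
$$\overline{\mathbb Q}^{\,rs}\to\mathbb C/\mathbb L,\qquad(c_{ij})\mapsto\sum c_{ij}\langle P_i,Q_j\rangle,$$
embeds in $X^\perp$ by $(c_{ij})\mapsto(\sum_ic_{ij}P_i)_j$. Hence the image has dimension at least $rs-s^2$. ∎

**Proof of Corollary 2.** Theorem 1 with $(r,s)=(2,1)$ gives (3). It also shows that $\langle P,P\rangle$ and $\langle Q,P\rangle$ are not both in $\mathbb L$. So the binary quadratic form $\hat h(aP+bQ)$, with values in $\mathbb C/\mathbb L$, is nonzero. It therefore vanishes on at most two rational lines, which is (1).

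For (2), take $s=\lfloor r/2\rfloor$ and note that the heights and the pairings span the same space.

For (4), Mestre [Me] proved that every $j\in\mathbb Q$ is the invariant of an elliptic curve over $\mathbb Q$ of rank at least $2$. Apply (1) to such a curve with $j=j(E)$, and use the invariance of canonical heights under isomorphisms over $\overline{\mathbb Q}$. ∎

**Proof of Corollary 4.** The Weil restriction $A'=\operatorname{Res}_{K/\mathbb Q}A$ has dimension $[K:\mathbb Q]\dim A$, and $A'(\mathbb Q)=A(K)$. The exterior product of the conjugates of $L$ descends to a symmetric ample bundle on $A'$, whose canonical height on $A'(\mathbb Q)$ is $[K:\mathbb Q]\hat h_L$.

By hypothesis, some $\mathbb Q$-simple abelian subvariety $B\subset A'$ has rank $r$ greater than its dimension $g$. The group $X=B(\mathbb Q)$ is $(r/g)$-dense in $B$. If all its heights were in $\mathbb L$, then $X^\perp$ would have dimension $r$. Theorem 3 would give $r\le g^2/r$, which is false.

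So $\hat h_L$ is nonzero modulo $\mathbb L$. Composing it with a suitable $\mathbb Q$-linear map $\mathbb C/\mathbb L\to\mathbb Q$ gives the required quadratic form. ∎

## 6. The $p$-adic height

We prove Theorem 5; we may assume $r\geq1$. Take $Y\subset\phi_L(\mathcal A(\mathbb Z))$ free of rank $r$, and form $\mathcal G$ as in §2.2. Choose independent points $x_1,\dots,x_r\in\mathcal A(\mathbb Z)$ and lifts $q_i\in\mathcal G(\mathbb Z)$.

We recall the construction of the pairing [Sc, MT, Za]. A splitting of the Hodge filtration splits the Lie algebra of every extension of $A$ by $\mathbb G_m$. It thus gives an isomorphism
$$\operatorname{Lie}G(\mathbb Q_p)\simeq\mathbb Q_p^r\oplus\operatorname{Lie}A(\mathbb Q_p).$$
When the height is computed with the integral lift $q_i$, the local terms away from $p$ vanish. So, up to a nonzero normalizing constant, $(\langle x_i,\eta_j\rangle_p)_j$ is the first component of $\log_Gq_i$.

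Let $n$ be the dimension of the $\mathbb Q_p$-span of the $\log_Gq_i$. The pairing then has rank at least $n-g$, and it suffices to prove that $2n\ge r$. Suppose instead that $2n<r$. Fix $\varepsilon>0$ with
$$(2+\varepsilon)(n+1)<r+2.$$
For large $N$, put $\lambda=1$, $U=N^2$ and $V=\lfloor N^{2+\varepsilon}\rfloor$.

*The auxiliary section.* After replacing the $x_i$ and $q_i$ by multiples, we have $q_i=\exp v_i$ with $v_i\in p^2\operatorname{Lie}\mathcal G(\mathbb Z_p)$. Let $\partial_1,\dots,\partial_n$ be a basis of the $\mathbb Z_p$-module spanned by the $v_i$. Let $\chi$ be a frame of $L$ on a neighbourhood in $\mathcal A$ of the origin of the fibre at $p$.

For $\varphi\in\mathcal F(1,N)$ and $z\in\mathbb Z_p^n$, Taylor's formula gives
$$(\varphi/\chi^2)\Bigl(\exp\sum z_i\partial_i\Bigr)=\sum_{j\in\mathbb N^n}\frac{\partial^j(\varphi/\chi^2)(0)}{j!}\,z^j.$$
The coefficient of $z^j$ lies in $(p^{2|j|}/j!)\mathbb Z_p\subset p^{|j|}\mathbb Z_p$.

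There are at most $V^n$ indices with $|j|<V$, and there are at least $N^r$ sections $\varphi$. By the choice of $\varepsilon$, we have $p^{V^{n+1}}<e^{UN^r}$ for large $N$. The box principle therefore gives a nonzero combination $f$ of the $\varphi$, with integer coefficients of absolute value at most $e^U$, all of whose Taylor coefficients are divisible by $p^V$.

*Vanishing.* Put $d=\dim G$ and $\Sigma=\{\sum n_iq_i:0\le n_i\le N\log N\}$. Let $q\in\Sigma(d)$ and $x=\pi(q)$. The number $\xi=f(q)/\mathbf e_x^2$ is an integer. It is divisible by $p^V$, because $\chi(x)/\mathbf e_x$ is a $p$-adic unit. On the other hand, (1) and (4) give
$$|\xi|\le\exp\bigl(cN^2(\log N)^2\bigr).$$
Hence $\xi=0$ for large $N$.

*Contradiction.* Apply Lemma 8 with no additive factor, $W=0$ and $S=0$. It gives a connected subgroup $H\ne G$ with
$$\#\bigl((\Sigma+H)/H\bigr)\le cN^{s'}\le cN^r.\tag{10}$$

We have $\pi(H)\ne A$. Otherwise $G/H$ would be a nontrivial torus, whereas $G$ has no nontrivial character because $Y\to A^\vee$ is injective.

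The identity component of the Zariski closure of $A(\mathbb Q)\cap\pi(H)$ is therefore a proper abelian subvariety defined over $\mathbb Q$. It is zero, as $A$ is $\mathbb Q$-simple. So the $x_i$ remain independent in $A/\pi(H)$, and the left side of (10) is at least $(N\log N)^r$. This is impossible for large $N$. ∎
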